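\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{remark}[theorem]{Remark}
\newcounter{step}[theorem]
\renewcommand{\thestep}{\thetheorem.\arabic{step}}
\newcommand{\step}[1]{\par\medskip\noindent\refstepcounter{step}{\bf\thestep. #1}\ }

\newcommand{\T}{\mathcal T}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\Ll}{\mathcal L}
\newcommand{\M}{\mathcal M}
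\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\KH}{K\!H}
\newcommand{\la}{\longrightarrow}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fp}{mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ac}{Ac}
\DeclareMathOperator{\eff}{eff}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\title{A Localisation Theorem for the K--Theory\\ of Triangulated Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

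Let $\Ss$ be a triangulated subcategory of a small triangulated category $\T$. There is an exact sequence
\[
K_0(\Ss)\la K_0(\T)\la K_0(\T/\Ss)\la 0 .
\]
When $\T$ comes with a model, this is the end of a long exact sequence of K--groups. The point of this article is to obtain a long exact sequence from the triangles alone. To every small triangulated category $\T$, in the sense of Verdier, we attach a spectrum $\KK(\T)$. It is functorial in all exact functors, and neither the categories nor the functors are assumed to have models. Our main result is

\medskip\noindent
{\bf Theorem \ref{loc} (Localisation).} {\em For every triangulated subcategory $\Ss$ of every small triangulated category $\T$, the sequence
\[
\KK(\Ss)\la\KK(\T)\la\KK(\T/\Ss)
\]
is a fibre sequence of spectra.}

\medskip
The definition of $\KK(\T)$ imitates that of $K_0(\T)$. The group $K_0(\T)$ is the cokernel of a map which takes a triangle $X\to Y\to Z\to\Sigma X$ to $[X]-[Y]+[Z]$. The spectrum $\KK(\T)$ is the cofibre of a map
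\[
\chi:\KH(\text{a category of triangles})\la\KH(\text{the additive category }\T)
\]
given by the same formula. Here $\KH$ is Weibel's homotopy K--theory. Distinguished triangles are not closed under extensions, so we have to admit some more, which we call unipotent.

A localisation theorem is of interest only if the theory has the right values. We check this in the two situations where one knows what they should be.

\medskip\noindent
{\bf Theorems \ref{heart} and \ref{model}.} {\em If $\T$ has a bounded $t$--structure with heart $\Hh$, then $\KK(\T)\simeq\KH(\Hh)$. If $\T$ is the homotopy category of a pretriangulated dg category $\C$, then $\KK(\T)\simeq\KH(\C)$.}

\medskip
Homotopy K--theory is Quillen's K--theory for noetherian abelian categories. The two also agree after inverting $p$ on $\mathbb Z/p^m$--linear categories, and modulo $p^m$ on $\mathbb Z[1/p]$--linear ones \cite{We,Ta}. The reader may still wish for Quillen's K--theory throughout, or at least for the usual $K_0$. Each wish fails on its own.

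\medskip\noindent
{\bf Theorems \ref{nogo1} and \ref{nogo2}.} {\em No functor on triangulated categories takes $D^b(\E)$ to $K_2(\E)$, naturally in the exact category $\E$. No functor from triangulated categories to spectra, which satisfies localisation and respects filtered colimits and idempotent completion, has $\pi_0=K_0$ on all idempotent complete categories.}

\medskip
Let us review what was known. Neeman attached K--theory spaces to triangulated categories, and proved a theorem of the heart for a version whose simplices lift to models; see \cite{N2}, and \cite{N3} for a survey. That version is not a functor. In the introduction to \cite{N2} he announces three conjectures, on agreement with Quillen's theory for exact categories, on localisation and on d\'evissage, and he reports that he could not adapt Quillen's proof of localisation. For the functorial versions of his construction, Muro, Tonks and Witte \cite{MTW} treated $K_1$. Schlichting \cite{S1} showed that no functor on triangulated categories satisfies both localisation and agreement, and Muro and Raptis \cite{MR} showed that the K--theory of derivators cannot satisfy both. The positive results, from the localisation theorems of \cite{TT,S2} to the theorems of the heart of \cite{Ba,AGH,E}, assume a model. Models need not exist \cite{MSS,RV2}. I know of no earlier higher K--theory with a localisation sequence for all triangulated categories.

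We do not compare $\KK(\T)$ with Neeman's simplicial sets. Thus we solve the problem of finding a K--theory of triangulated categories with a localisation theorem, but we make no claim about his particular spaces.

A reader who only wants the idea should look at Section~\ref{Sdef} and at the statement of Theorem~\ref{key}. That theorem says that the choice of a triangle on a given morphism is invisible to $\KH$, although no such choice need be functorial. A reader who wants to check Theorem~\ref{loc} needs Sections~\ref{Stools} to \ref{Sloc}. Sections~\ref{Svalues} and \ref{Snogo} do not depend on Section~\ref{Sloc}.

A note on where the ideas come from. The abelian envelope of a triangulated category is due to Freyd \cite{F} and Verdier \cite{Ve}, and its behaviour under quotients was studied by Krause \cite{Kr}. Heller \cite{He} encoded the triangulation in it. Vaknin \cite{Va} enlarged the class of triangles for the purposes of K--theory, in a different way from ours. The practice of resolving a category by its underlying additive category and its effaceable functors goes back to Auslander, and was brought into K--theory in \cite{S2,N4,RSW}. Step~\ref{splitpart} is modelled on Waldhausen's treatment of Nil categories \cite{Wa}. The deepest result we use is Efimov's recent theorem of the heart for $\KH$ \cite{E}. We apply it to auxiliary categories, which have models even when $\T$ does not.

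\section{What We Need from the K--Theory of Categories with Models}\label{Stools}

All categories are essentially small, except for categories of modules and of ind--objects. Stable $\infty$--categories are $\mathbb Z$--linear, so that they may be read as pretriangulated dg categories. Grading is cohomological. A dg category is {\em connective} if its complexes of morphisms have no cohomology in positive degrees. Verdier sequences are understood up to direct summands. For an exact category $\E$ we write $\KH(\E)$ for $\KH(D^b\E)$. The underlying additive category is $\E^\oplus$, and $\KH(\E^\oplus)=\KH(\Perf\E^\oplus)$.

\begin{reminder} We use the following facts.

\step{}\label{Floc} $\KH$ takes Verdier sequences to fibre sequences, and commutes with filtered colimits. In particular it is additive on cofibre sequences of exact functors.

\step{}\label{Fgr} If a linear category $R$ is graded by the non--negative integers, then $\KH(R_0)\simeq\KH(R)$ \cite{We}.

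\step{}\label{Ftr} If $R$ is a connective dg category, then $\KH(R)\simeq\KH(H^0R)$ \cite[\S3]{LT}.

\step{}\label{Fconn} Let $R$ be connective, and let $W$ be a set of morphisms of $H^0R$. The quotient of $\Perf R$ by the cones on $W$ is $\Perf R'$, where $R'$ is connective and $H^0R'=(H^0R)[W^{-1}]$. Indeed, $R'$ is a pushout of connective dg categories, and $H^0$ preserves such pushouts.

\step{}\label{Fef} (Efimov \cite[Introduction]{E}.) If a stable $\infty$--category $\C$ has a bounded $t$--structure with heart $\A$, then $\KH(\A)\to\KH(\C)$ is an equivalence. If $\B\to\A$ is an exact and fully faithful functor of abelian categories, and every object of $\A$ has a finite filtration with quotients in $\B$, then $\KH(\B)\to\KH(\A)$ is an equivalence.

\step{}\label{Fserre} With $\C$ and $\A$ as in \ref{Fef}, let $\Z\subset\A$ be a Serre subcategory. The quotient of $\C$ by the objects with cohomology in $\Z$ has a bounded $t$--structure with heart $\A/\Z$; see \cite[\S2]{AGH}. By \ref{Floc} and \ref{Fef}, $\KH(\Z)\to\KH(\A)\to\KH(\A/\Z)$ is therefore a fibre sequence.
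\end{reminder}

\begin{reminder}\label{exact}
An extension--closed subcategory of a stable $\infty$--category is an exact $\infty$--category \cite{Ba}. We call its exact sequences {\em conflations}, and their second maps {\em deflations}. Let $\N$ be any exact $\infty$--category. A functor on its homotopy category is {\em effaceable} if it has the form
\[
\coker\big(\Hom(-,N)\la\Hom(-,N'')\big)
\]
for a deflation $N\to N''$. These functors form an abelian category $\eff\N$, with pointwise kernels and cokernels. There is a Verdier sequence
\[
\Ac\N\la\Perf\N^\oplus\la\St\N ,
\]
in which $\Ac\N$ has a bounded $t$--structure, induced by the pointwise one, with heart $\eff\N$. The functor $\N\to\St\N$ is the universal exact functor to a stable $\infty$--category. It is fully faithful and bijective on $\Ext^1$. For an ordinary exact category, $\St\E=D^b\E$. For all this see \cite{Kl,SW} or \cite[\S1]{E}. We note two consequences.

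\step{}\label{Fsub} The image of a map $\Hom(-,L)\to E$, with $E$ effaceable, is effaceable. To see it, lift the map to $L\to N''$ and pull back the deflation. In particular every element of $E(L)$ is killed by a deflation onto $L$.

\step{}\label{Feff} For $n\ge1$, every element of $\Ext^n_{\St\N}(L,L')$ is killed by a deflation onto $L$. For the fibre of the map from $\RHom_{\Perf\N^\oplus}(-,L')$ to $\RHom_{\St\N}(-,L')$ is a filtered colimit of objects of $\Ac\N$. Hence $\Ext^n_{\St\N}(-,L')$ is a filtered colimit of effaceable functors.
\end{reminder}

\begin{lemma}\label{delta}
Let $E^*\to D^*$ be a map of contravariant $\delta$--functors on an exact $\infty$--category, which is bijective in degree $1$. Suppose that, for $n\ge2$, we have $D^n=0$ and every element of $E^n$ is killed by a deflation. Then $E^n=0$ for $n\ge2$.
\end{lemma}

\begin{proof}
An element of $E^n(N'')$ comes from $E^{n-1}(N')$, for some conflation $N'\to N\to N''$. If $n=2$, the map $D^1(N)\to D^1(N')$ is onto. So is $E^1(N)\to E^1(N')$, and the element vanishes. For $n>2$ use induction.
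\end{proof}

\section{Unipotent Triangles and the Definition of $\KK$}\label{Sdef}

Let $\T$ be a triangulated category. We write $\fp\T$ for the category of finitely presented functors $\T^{op}\to Ab$, and identify $\T$ with the representable functors. The category $\fp\T$ is abelian. Its projectives and its injectives are both the direct summands of objects of $\T$. Every object is the image of a morphism of $\T$, and $\T\to\fp\T$ is the universal homological functor \cite{F,Ve}. Let $\sHom(F,F')$ denote the morphisms in $\fp\T$, modulo those which factor through a projective.

The category $\Perf\T^\oplus$ is the thick subcategory of $D^b(\fp\T)$ generated by $\T$. There are two shifts on $D^b(\fp\T)$, and they must be kept apart. One is the shift $[1]$ of complexes. The other is the suspension $\Sigma$ of $\T$, extended to $\fp\T$ and applied to each term. Put
\[
\Psi=\Sigma^{-1}[3].
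\]

Given $F\in\fp\T$, choose a distinguished triangle $X\to Y\to Z\to\Sigma X$ with $F=\coker(Y\to Z)$. The sequence
\[
0\la\Sigma^{-1}F\la X\la Y\la Z\la F\la0
\]
is exact. Thus the complex $X\to Y\to Z$, in degrees $-2$, $-1$ and $0$, has $H^0=F$ and $H^{-2}=\Sigma^{-1}F$, and no other cohomology. It is the fibre of a morphism
\[
\theta_F:F\la\Psi F .
\]

\begin{lemma}\label{heller}
The homotopy class of $\theta_F$ does not depend on the triangle, and $\theta_{F'}f=\Psi(f)\theta_F$ for all $f:F\to F'$. The map $f\mapsto\theta_{F'}f$ is a bijection
\[
\sHom(F,F')\la\Hom(F,\Psi F')=\Ext^3(F,\Sigma^{-1}F').
\]
\end{lemma}

\begin{proof}
A morphism $f$ lifts to the presentations, and then to a morphism of triangles. This induces $f$ on $H^0$ and $\Sigma^{-1}f$ on $H^{-2}$. The formula follows, and the case $f=1$ gives the independence. By the exact sequence above, $\Ext^3(F,\Sigma^{-1}F')$ is the group of maps $\Sigma^{-1}F\to\Sigma^{-1}F'$ modulo those which extend to $X$. Since projectives are injective, these are exactly the maps which factor through a projective.
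\end{proof}

The lemma makes $\theta$ natural in the homotopy category, and nothing more. We will see in Theorem~\ref{model} that a model makes it natural coherently. Without a model, we carry the morphism $F\to\Psi F$ along as part of the data.

\begin{definition}\label{defN}
Let $\Ll$ be the stable $\infty$--category of pairs $(M,\varphi)$, with $M\in D^b(\fp\T)$ and $\varphi:M\to\Psi M$. The complex of morphisms from $(M,\varphi)$ to $(M',\varphi')$ is the fibre of
\[
d:\RHom(M,M')\la\RHom(M,\Psi M'),\qquad d(f)=\varphi'f-\Psi(f)\varphi .
\]
There are two exact functors $\Ll\to D^b(\fp\T)$, namely
\[
U(M,\varphi)=M\qquad\text{and}\qquad\chi(M,\varphi)=\fib\varphi .
\]
Suppose $F\in\fp\T$. By Lemma~\ref{heller}, any $\varphi:F\to\Psi F$ is homotopic to $\theta_F(1+z)$ for a unique $z\in\sHom(F,F)$. We call $z$ the {\em defect}. The pair $(F,\varphi)$ is a {\em unipotent triangle} if its defect is nilpotent. For a full extension--closed subcategory $\E\subset\fp\T$, we let $\N(\E)\subset\Ll$ be the full subcategory of unipotent triangles with $F\in\E$.
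\end{definition}

Two observations will be used repeatedly.

\step{}\label{lift} A map $f:F\to F'$ underlies a morphism $(F,\varphi)\to(F',\varphi')$ if and only if $z'f=fz$ in $\sHom(F,F')$. This is because $d(f)=\theta_{F'}(z'f-fz)$.

\step{}\label{post} Let $C\in D^b(\fp\T)$ have cohomology only in degrees $0$ and $-2$, and suppose we are given an isomorphism $H^{-2}C\cong\Sigma^{-1}H^0C$. The truncation triangle of $C$ gives an object $(H^0C,\varphi)$ of $\Ll$, on which $\chi$ takes the value $C$. This is functorial in $C$ and the isomorphism, because truncation is. The complexes $X\to Y\to Z$ coming from distinguished triangles give the objects of defect zero.

\begin{lemma}
$\N(\E)$ is closed under extensions in $\Ll$, and $\chi$ takes it into $\Perf\T^\oplus$.
\end{lemma}

\begin{proof}
Let $(F',\varphi')\xrightarrow{i}(F,\varphi)\xrightarrow{p}(F'',\varphi'')$ be a cofibre sequence with outer terms in $\N(\E)$. Then $F\in\E$. Choose $r$ with $(z')^r=0$ and $(z'')^r=0$. By \ref{lift} we have $pz^r=0$ in $\sHom(F,F'')$. Maps from projectives lift through $p$, and so $z^r=ig$ for some $g\in\sHom(F,F')$. Hence $z^{2r}=i(z')^rg=0$.

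Next let $(F,\varphi)$ be unipotent, and lift $1+z$ to $u:F\to F$. Then $u$ is invertible modulo projectives, hence in $D^b(\fp\T)/\Perf\T^\oplus$. So is $\theta_F$, whose fibre is $X\to Y\to Z$. Therefore $\varphi=\theta_Fu$ has its fibre in $\Perf\T^\oplus$.
\end{proof}

Thus $\N(\E)$ is an exact $\infty$--category. We write $\KH(\N(\E))$ for $\KH(\St\N(\E))$.

\begin{definition}
The K--theory spectrum of the triangulated category $\T$ is
\[
\KK(\T)=\cofib\Big(\chi:\KH(\N(\fp\T))\la\KH(\T^\oplus)\Big).
\]
\end{definition}

An exact functor $\T\to\T'$ induces an exact functor $\fp\T\to\fp\T'$, which commutes with $\Sigma$ and preserves projectives. So it induces a functor between the categories $\Ll$, commuting with $U$ and $\chi$. It preserves the classes $\theta_F$, and hence unipotence. In this way $\KK$ is a functor on the $(2,1)$--category of triangulated categories, exact functors and their isomorphisms. It does not distinguish $\T$ from its idempotent completion.

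We close the section by producing some conflations.

\begin{lemma}\label{horse}
Every short exact sequence $0\to F'\to F\to F''\to0$ in $\fp\T$ underlies a cofibre sequence in $\Ll$ whose three terms have defect zero.
\end{lemma}

\begin{proof}
Choose presentations $Y'\to Z'$ of $F'$ and $Y''\to Z''$ of $F''$. The horseshoe lemma gives a presentation $Y\to Z$ of $F$, with $Y=Y'\oplus Y''$ and $Z=Z'\oplus Z''$. Apply the $3\times3$ lemma \cite[1.1.11]{BBD} to the square formed by $Y'$, $Z'$, $Y$ and $Z$. We obtain morphisms of distinguished triangles
\[
\begin{CD}
X'@>>>Y'@>>>Z'@>>>\Sigma X'\\
@VVV@VVV@VVV@VVV\\
X@>>>Y@>>>Z@>>>\Sigma X\\
@VVV@VVV@VVV@VVV\\
X''@>>>Y''@>>>Z''@>>>\Sigma X''
\end{CD}
\]
in which $X'\to X\to X''$ is part of a distinguished triangle. The map $Y''\to Z''$ is the given one, since $Y\to Y''$ is an epimorphism. The kernel of $X'\to X$ lies in $\ker(X'\to Y')=\Sigma^{-1}F'$, which injects into $\Sigma^{-1}F\subset X$. So $X'\to X$ is a monomorphism, and its triangle splits. The first three columns thus form a short exact sequence of complexes. Now apply \ref{post}.
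\end{proof}

\section{Why It Does No Harm to Choose a Triangle}\label{Skey}

\begin{theorem}\label{key}
For every full extension--closed subcategory $\E\subset\fp\T$, the functor $U$ induces an equivalence
\[
\KH(\N(\E))\la\KH(\E).
\]
\end{theorem}

\begin{proof}
Write $\N=\N(\E)$. Let $\N^s$ be the same $\infty$--category, with only those conflations which $U$ takes to split sequences. By Reminder~\ref{exact} we have a map of Verdier sequences
\[
\begin{CD}
\Ac\N/\Ac\N^s@>>>\St\N^s@>>>\St\N\\
@VVV@VVV@VVV\\
\Ac\E@>>>\Perf\E^\oplus@>>>D^b\E .
\end{CD}
\]
We will prove that the left and the middle vertical arrows induce equivalences on $\KH$. The first two steps deal with the left, and the last two with the middle.

\step{The defect acts on effaceable functors.}
Let $U_!$ be the right exact extension of $U$ to finitely presented functors. It takes the functor $E$ defined by a deflation $N\to N''$ to the one defined by $UN\to UN''$. So $\Ac\N\to\Ac\E$ is $t$--exact, and $U_!:\eff\N\to\eff\E$ is exact. We have $U_!E=0$ precisely when $UN\to UN''$ splits. The kernel of $U_!$ is therefore $\eff\N^s$. By \ref{Fserre}, the category $\Ac\N/\Ac\N^s$ has a bounded $t$--structure with heart
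\[
\G=\eff\N/\eff\N^s,
\]
and $U_!:\G\to\eff\E$ is exact and faithful.

Now $U_!E$ is a quotient of $\sHom(-,UN'')$, because maps from projectives lift to $UN$. By \ref{lift}, the defect of $N''$ induces an endomorphism $z$ of $U_!E$. It is nilpotent. It is natural in $E$, again by \ref{lift}, since a map of effaceable functors lifts to the objects $N''$. We have refined $U_!$ to an exact and faithful functor
\[
\G\la\Nil(\eff\E),
\]
whose target consists of the objects of $\eff\E$ equipped with a nilpotent endomorphism.

\step{This functor is full.}
Let $E_1$ and $E_2$ be effaceable, given as quotients of $\Hom(-,N_1)$ and $\Hom(-,N_2)$. Let $\alpha:U_!E_1\to U_!E_2$ commute with $z$. Put $F=UN_1$, and lift $\alpha$ to $a:F\to UN_2$. Let
\[
f=(1,a):F\la U(N_1\oplus N_2).
\]
Choose an endomorphism $\tilde z$ representing the defect of $N_1\oplus N_2$, and $r\geq 1$ such that $\tilde z^r$ factors through a projective. Let $L\in\N$ be an object with $UL=F^r$, whose defect moves each summand to the next and kills the last. By \ref{lift}, the map
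\[
(f,\tilde zf,\dots,\tilde z^{r-1}f):F^r\la U(N_1\oplus N_2)
\]
underlies a morphism $L\to N_1\oplus N_2$. Let $\Gamma$ be the image of $\Hom(-,L)$ in $E_1\oplus E_2$. It is effaceable by \ref{Fsub}.

The subobject $U_!\Gamma\subset U_!E_1\oplus U_!E_2$ is the sum of the images of the $\tilde z^if$. The image of $f$ is the graph of $\alpha$, and this graph is stable under $z$. So $U_!\Gamma$ is the graph of $\alpha$. It follows that $\Gamma\to E_1$ is invertible in $\G$, and that $E_1\leftarrow\Gamma\to E_2$ lifts $\alpha$.

Thus $\G$ is a full exact abelian subcategory of $\Nil(\eff\E)$. By Lemma~\ref{horse} it contains all the objects with $z=0$, and these form a copy of $\eff\E$. By fullness, $z$ is an endomorphism in $\G$. The kernels of its powers filter each object of $\G$, with quotients in $\eff\E$. By \ref{Fef}, the inclusion $\eff\E\to\G$ is an equivalence on $\KH$. So is its retraction $U_!$. By \ref{Fef} once more, so is the left vertical arrow.

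\step{An embedding of $\St\N^s$.}\label{embed}
Let $R=\E^\oplus$, and consider the connective $R$--bimodule
\[
m(F,F')=\tau^{\le0}\RHom(F,\Psi F').
\]
Glue two copies of $R$ along the bimodule $\Hom\oplus\, m$. The result is a connective dg category $\B$. It has objects $F_0$ and $F_1$ for each $F\in\E$, and
\[
\B(F_i,F'_i)=\Hom(F,F'),\qquad\B(F_1,F'_0)=\Hom(F,F')\oplus m(F,F'),\qquad\B(F_0,F'_1)=0 .
\]
For $N=(F,\varphi)\in\N$, let $w_N=(1,\varphi):F_1\to F_0$, and let $c(N)\in\Perf\B$ be its cone. Then $c$ is an exact functor on $\N^s$, since $N\mapsto F_0$ and $N\mapsto F_1$ are.

The complex of morphisms from $c(N)$ to $c(N')$ is the fibre of
\[
\Hom(F,F')^2\la\Hom(F,F')\oplus m(F,F'),\qquad(f_1,f_0)\mapsto\big(f_1-f_0,\ \varphi'f_1-\Psi(f_0)\varphi\big).
\]
Cancelling one copy of $\Hom(F,F')$, we find the fibre of $d:\Hom(F,F')\to m(F,F')$. Compare this with Definition~\ref{defN}. In degrees $\le0$ we get the morphisms of $\N$. In degree $1$ we get the cokernel of $\Hom(F,F')\to H^0m(F,F')$. This is the kernel of $\Ext^1_\Ll(N,N')\to\Ext^1(F,F')$, in other words $\Ext^1_{\N^s}(N,N')$. On both sides, an element $e$ corresponds to the extension $F'\oplus F$ whose structure map is triangular, with entries $\varphi'$, $e$ and $\varphi$. In degrees $\ge2$ we get zero.

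By \ref{Feff} and Lemma~\ref{delta}, the functor $\St\N^s\to\Perf\B$ is fully faithful. Its image is generated by the cones on the set $W$ of all the $w_N$.

\step{The quotient.}\label{splitpart}
By \ref{Floc}, \ref{Ftr} and \ref{Fconn}, we now have a fibre sequence
\[
\KH(\N^s)\la\KH(\B)\la\KH\big((H^0\B)[W^{-1}]\big).
\]
In $H^0\B$ the lack of coherence has disappeared. Lemma~\ref{heller} identifies the bimodule $H^0m$ with $\sHom$, and $w_N$ with $(1,1+z)$. After the automorphism $(f,g)\mapsto(f,g-f)$ of $\Hom\oplus\,\sHom$, we have $w_N=(1,z)$.

First invert the maps $(1,0)$. They are natural in $F$, so this identifies the two copies of $R$. What results is the tensor algebra over $R$ on the bimodule $\sHom$, that is
\[
R'=\Hom\ \oplus\ x\,\sHom\ \oplus\ x^2\,\sHom\ \oplus\cdots ,
\]
with $x$ central. The other $w_N$ become $1+xz$. They are already invertible, because $z$ is nilpotent. Hence $(H^0\B)[W^{-1}]$ is equivalent to $R'$, and $\KH(R')\simeq\KH(R)$ by \ref{Fgr}.

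By additivity $\KH(\B)\simeq\KH(R)\oplus\KH(R)$. The second map of the fibre sequence is the sum, and the first is $(U,-U)$. Therefore $U:\KH(\N^s)\to\KH(R)$ is an equivalence. This is the middle vertical arrow, and the proof is complete.
\end{proof}

Thus there is a natural fibre sequence $\KH(\fp\T)\to\KH(\T^\oplus)\to\KK(\T)$. In particular, $\KK$ commutes with filtered colimits. The proof has a by--product, which lets us check many assertions on distinguished triangles only.

\begin{lemma}\label{thick}
In $\St\N(\E)$, every unipotent triangle $(F,\varphi)$ lies in the thick subcategory generated by $(F,\theta_F)$.
\end{lemma}

\begin{proof}
In $H^0\B$, invert the single map $(1,0):F_1\to F_0$. Then $(0,1)$ becomes an endomorphism $x$ of $F$, commuting with $\Hom(F,F)$. The map $(1,z)$ becomes $1+xz$, which is invertible. By \ref{Fconn}, the object $c(F,\varphi)$ vanishes in the quotient of $\Perf\B$ by $c(F,\theta_F)$. By \ref{embed} the assertion holds in $\St\N^s$, and hence in $\St\N(\E)$.
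\end{proof}

\section{The Localisation Theorem}\label{Sloc}

\begin{theorem}\label{loc}
Let $\Ss$ be a triangulated subcategory of $\T$, and let $\Q=\T/\Ss$. Then
\[
\KK(\Ss)\la\KK(\T)\la\KK(\Q)
\]
is a fibre sequence.
\end{theorem}

\begin{proof}
Neither $\KH(\T^\oplus)$ nor $\KH(\fp\T)$ satisfies localisation. We compute the error in each case, and then show that $\chi$ identifies the two errors. Recall that a morphism of $\T$ vanishes in $\Q$ if and only if it factors through $\Ss$. In each three--term sequence below the composite functor is zero, and this supplies the null homotopy.

\step{The error for the additive categories.}\label{erradd}
Let $\bar\T$ be the additive quotient of $\T$ by the morphisms which factor through $\Ss$. For $Y\in\T$ we have
\[
\Q(-,Y)=\colim\T(-,Z)=\colim\bar\T(-,Z),
\]
a filtered colimit over the maps $Y\to Z$ with cone in $\Ss$. So if we restrict the module $\Q(-,Y)$ to $\T$ or to $\bar\T$, and then take the derived extension of scalars back to $\Q$, we recover $\Q(-,Y)$. Extension of scalars is therefore a localisation of derived categories of modules. Its kernel is generated by the complexes $Y\to Z$. By \cite[Theorem 2.1]{N1} there are Verdier sequences
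\[
\J\la\Perf\T^\oplus\la\Perf\Q^\oplus\qquad\text{and}\qquad\bar\J\la\Perf\bar\T\la\Perf\Q^\oplus ,
\]
in which the thick subcategories $\J$ and $\bar\J$ are generated by these complexes. Let $\rho:\J\to\bar\J$ be extension of scalars.

Apply \ref{Fconn} to the maps $0\to s$ with $s\in\Ss$, and then \ref{Ftr}. We find that $\KH(\Ss^\oplus)\to\KH(\T^\oplus)\to\KH(\bar\T)$ is a fibre sequence. Hence so is
\begin{equation}\label{eqadd}
\KH(\Ss^\oplus)\la\KH(\J)\stackrel{\rho}{\la}\KH(\bar\J).
\end{equation}

\step{The kernel for the abelian categories.}
Let $\Z$ be the kernel of the exact functor $\fp\T\to\fp\Q$. It consists of the images of the morphisms of $\T$ which factor through $\Ss$. The homological functor $\T\to(\fp\T)/\Z$ kills $\Ss$, and so extends to an exact functor on $\fp\Q$. By the universal properties, this is inverse to $(\fp\T)/\Z\to\fp\Q$.

Let $\V\subset\Z$ consist of the subobjects of objects of $\Ss$. It is closed under subobjects. It is closed under extensions in $\fp\T$, since the objects of $\Ss$ are injective. The image of a composite $X\to s\to Y$ is a quotient of the image of $X\to s$, so every object of $\Z$ has a resolution of length one by objects of $\V$. Therefore $D^b\V\simeq D^b\Z$. By \ref{Fserre} we have a fibre sequence
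\begin{equation}\label{eqker}
\KH(\V)\la\KH(\fp\T)\la\KH(\fp\Q).
\end{equation}

\step{A functor from $\V$ to $\bar\J$.}\label{sigma}
For $G\in\V$ put $\bar G=G\otimes_\T\bar\T$. This is the quotient of $G$ by the images of all maps from objects of $\Ss$. Write $G$ as the image of a map $Z\to s$ with $s\in\Ss$, and complete to a distinguished triangle
\[
\Sigma^{-1}s\la Y\la Z\la s .
\]
The complex $\Sigma^{-1}s\to Y\to Z$ is $\chi(G,\theta_G)$, and it is the beginning of a projective resolution of $G$. Over $\bar\T$ it becomes $0\to Y\to Z$. Now $Y\to Z$ is a monomorphism in $\bar\T$, because it is invertible in $\Q$ and $\bar\T\to\Q$ is faithful. We conclude that
\[
\mathrm{Tor}_1^\T(G,\bar\T)=0\qquad\text{and}\qquad\rho\chi(G,\theta_G)\simeq\bar G .
\]
So $G\mapsto\bar G$ is an exact functor $\sigma:\V\to\bar\J$, whose image generates $\bar\J$.

\step{The error for the abelian categories.}
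The category $\fp\Ss$ is a full exact abelian subcategory of $\fp\T$. It lies in $\V$, and $\sigma$ kills it. We claim that
\[
D^b(\fp\Ss)\la D^b\V\stackrel{\sigma}{\la}\bar\J
\]
is a Verdier sequence. The first functor is fully faithful, since resolutions by objects of $\Ss$ are projective resolutions in both categories.

Fix $G'\subset s$ in $\V$. A map from an object of $\fp\Ss$ to $G'$ has the same image as its composite to $s$, and that image lies in $\fp\Ss$. So the subobjects $M\subset G'$ with $M\in\fp\Ss$ form a directed system, and $\colim G'/M=\bar G'$. Each $G'/M$ is in $\V$, being contained in $s/M\in\fp\Ss$.

For $M'\in\fp\Ss$ we have $\colim_M\Ext^*_\V(M',G'/M)=0$. To see this, resolve $M'$ by objects of $\Ss$, on which $\bar G'$ vanishes. Thus the ind--object $\{G'/M\}$ is right orthogonal to $D^b(\fp\Ss)$, and it differs from $G'$ by the ind--object $\{M\}$ of $D^b(\fp\Ss)$. It follows that the morphisms $G\to G'[n]$ in the Verdier quotient are
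\[
E^n(G)=\colim_M\Ext^n_\V(G,G'/M).
\]
Consider the maps
\[
E^n(G)\stackrel{\sigma}{\la}\Ext^n_{\bar\T}(\bar G,\bar G')\la\Ext^n_\T(G,\bar G'),
\]
the last two groups being formed in the categories of all modules. For $n\le1$ the composite is bijective, because $\V$ is closed under extensions and $G$ has a resolution by finitely generated projectives. For $n\le1$ the second map is bijective, because $\mathrm{Tor}_1^\T(G,\bar\T)=0$. For $n\ge2$ the middle group vanishes, since $\bar G$ has projective dimension at most one. By \ref{Feff} and Lemma~\ref{delta}, $\sigma$ is bijective for all $n$.

This proves the claim, and gives a fibre sequence
\begin{equation}\label{eqab}
\KH(\fp\Ss)\la\KH(\V)\stackrel{\sigma}{\la}\KH(\bar\J).
\end{equation}

\step{The two errors agree.}
An object of $\N(\V)$ becomes zero over $\Q$, so $\chi$ takes $\N(\V)$ into $\J$. The natural map $\chi\to U$ gives
\[
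\rho\chi(G,\varphi)\la G\otimes^L_\T\bar\T\la\bar G .
\]
This is a natural transformation $\rho\chi\to\sigma U$ of exact functors on $\N(\V)$. By \ref{sigma} it is invertible on the objects $(G,\theta_G)$. By Lemma~\ref{thick} it is invertible. Now consider the commutative diagram
\[
\begin{CD}
\KH(\N(\fp\Ss))@>>>\KH(\N(\V))@>{\rho\chi}>>\KH(\bar\J)\\
@V{\chi}VV@V{\chi}VV@|\\
\KH(\Ss^\oplus)@>>>\KH(\J)@>{\rho}>>\KH(\bar\J).
\end{CD}
\]
The bottom row is \eqref{eqadd}. By Theorem~\ref{key} and the isomorphism $\rho\chi\simeq\sigma U$, the top row is \eqref{eqab}. Both are fibre sequences, so the left square is cartesian. In other words,
\[
\KK(\Ss)\simeq\cofib\big(\KH(\N(\V))\la\KH(\J)\big).
\]
Finally, consider
\[
\begin{CD}
\KH(\N(\V))@>>>\KH(\N(\fp\T))@>>>\KH(\N(\fp\Q))\\
@V{\chi}VV@V{\chi}VV@V{\chi}VV\\
\KH(\J)@>>>\KH(\T^\oplus)@>>>\KH(\Q^\oplus).
\end{CD}
\]
The top row is a fibre sequence by Theorem~\ref{key} and \eqref{eqker}. The bottom row is one by \ref{erradd}. The cofibres of the columns are $\KK(\Ss)$, $\KK(\T)$ and $\KK(\Q)$.
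\end{proof}

Here are two consequences. The first returns to the sequence with which we began.

\begin{corollary}
On idempotent complete triangulated categories killed by a power of the prime $p$, there is a natural isomorphism $\pi_0\KK(\T)[1/p]\cong K_0(\T)[1/p]$. Thus $K_0[1/p]$ extends in both directions to a theory with long exact localisation sequences, in which quotients are idempotent completed.
\end{corollary}

\begin{proof}
After inverting $p$ we may replace $\KH$ by nonconnective K--theory, both for $\fp\T$ and for $\T^\oplus$ \cite{Ta}. We have $K_{-1}(\fp\T)=0$ by \cite{S2}. So $\pi_0\KK(\T)[1/p]$ is the cokernel of the map $K_0(\fp\T)[1/p]\to K_0(\T^\oplus)[1/p]$, which takes $[F]$ to $[X]-[Y]+[Z]$.
\end{proof}

\begin{corollary}[Mayer--Vietoris]
Let $\Ss_1$ and $\Ss_2$ be thick subcategories of $\T$. Suppose every map from an object of $\Ss_1$ to an object of $\Ss_2$ factors through $\Ss_1\cap\Ss_2$. Then the following square is cartesian.
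\[
\begin{CD}
\KK(\T/(\Ss_1\cap\Ss_2))@>>>\KK(\T/\Ss_1)\\
@VVV@VVV\\
\KK(\T/\Ss_2)@>>>\KK(\T/\langle\Ss_1,\Ss_2\rangle)
\end{CD}
\]
\end{corollary}

\begin{proof}
The hypothesis makes $\Ss_1/(\Ss_1\cap\Ss_2)\to\T/\Ss_2$ fully faithful \cite{Ve}. By Theorem~\ref{loc}, both rows have fibre $\KK(\Ss_1/(\Ss_1\cap\Ss_2))$.
\end{proof}

\section{Hearts and Models}\label{Svalues}

\begin{theorem}\label{heart}
Let $\T$ be a triangulated category with a bounded $t$--structure, and let $\Hh$ be the heart. Then $\KK(\T)\simeq\KH(\Hh)$.
\end{theorem}

\begin{proof}
Let $Gr$ be the category of bounded graded objects of $\Hh$, and let $Gr_n$ consist of those in degrees $\le n$. Cohomology extends to an exact functor $H^*:\fp\T\to Gr$. On $\N(\fp\T)$ there is a natural cofibre sequence $\Sigma^{-1}U[2]\to\chi\to U$. By additivity, it gives a commutative square
\begin{equation}\label{eqsq}
\begin{CD}
\KH(\N(\fp\T))@>{\chi}>>\KH(\T^\oplus)\\
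@V{H^*U}VV@VV{H^*}V\\
\KH(Gr)@>{1+\Sigma^{-1}}>>\KH(Gr).
\end{CD}
\end{equation}
As $\KH(Gr)=\bigoplus_{\mathbb Z}\KH(\Hh)$, the cofibre of the bottom row is $\KH(\Hh)$. We must show that the square is cartesian.

\step{Reduction to an aisle.}
Let $\D_n\subset\fp\T$ consist of the objects which are at once quotients of an object of $\T^{\le n}$ and subobjects of an object of $\T^{\le n-1}$. It is closed under extensions, as the objects of $\T$ are projective and injective. Its objects are the cokernels of $Y\to Z$, for the distinguished triangles with $X,Y,Z\in\T^{\le n}$. By Lemma~\ref{thick}, $\chi$ takes $\N(\D_n)$ into $\Perf(\T^{\le n})^\oplus$. Hence \eqref{eqsq} is the colimit of the squares
\[
\begin{CD}
\KH(\N(\D_n))@>{\chi}>>\KH((\T^{\le n})^\oplus)\\
@VVV@VVV\\
\KH(Gr_{n-1})@>{1+\Sigma^{-1}}>>\KH(Gr_n).
\end{CD}
\]
It is enough to show these cartesian, and we may take $n=0$. Put $\C=\T^{\le0}$.

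\step{The category $\fp\C$.}
The restriction of $\T(-,X)$ to $\C$ is represented by $\tau^{\le0}X$. So $\C$ has weak kernels, $\fp\C$ is abelian, and restriction is an exact and essentially surjective functor $r:\fp\T\to\fp\C$. The projective resolution
\[
\cdots\la\Sigma^{-1}Y\la\Sigma^{-1}Z\la X\la Y\la Z
\]
restricts to a finite one, since the $t$--structure is bounded. Therefore $r$ induces an equivalence $\Perf\C^\oplus\simeq D^b(\fp\C)$.

The functor $H^0:\C\to\Hh$ takes weak kernel sequences to exact sequences, so it extends to an exact functor $\fp\C\to\Hh$. This has the fully faithful right adjoint $a\mapsto\C(-,a)$. Hence $\Hh=(\fp\C)/\W$, where $\W$ is its kernel.

The cokernel of a map $Y\to Z$ of $\C$ lies in $\W$ if and only if $H^0Y\to H^0Z$ is onto, that is if and only if the fibre $X$ lies in $\C$. So $r$ restricts to an equivalence $\D_0\to\W$, whose inverse is extension of scalars. The inverse is exact, because $X\to Y\to Z$ begins a projective resolution in both categories.

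\step{The square is cartesian.}
Composition with $\Sigma:\C\to\C$ is an exact endofunctor $\nu$ of $\fp\C$, and $r\Sigma^{-1}=\nu r$. The exact functors $H^{-i}=H^0\nu^i$ assemble to $H^*:\fp\C\to Gr_0$. This commutes with $\nu$, if on $Gr_0$ we let $\nu$ shift degrees up by one and discard degree $1$. The functor $r$ takes $\Sigma^{-1}U[2]\to\chi\to U$ to $\nu rU[2]\to r\chi\to rU$. So by Theorem~\ref{key}, our square is the outer rectangle of
\[
\begin{CD}
\KH(\W)@>>>\KH(\fp\C)@>{1+\nu}>>\KH(\fp\C)\\
@VVV@VVV@VVV\\
\KH(Gr_{-1})@>>>\KH(Gr_0)@>{1+\nu}>>\KH(Gr_0).
\end{CD}
\]
The left square is cartesian by \ref{Fserre}, since both quotient categories are $\Hh$. In both rows every object is killed by a power of $\nu$. As $\KH$ commutes with filtered colimits, the same is true of every element of a homotopy group. So both maps $1+\nu$ are equivalences, and the right square is cartesian too.
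\end{proof}

\begin{theorem}\label{model}
Let $\C$ be a pretriangulated dg category with homotopy category $\T$. Then $\KK(\T)\simeq\KH(\C)$, naturally in $\C$. In particular $\KK(D^b\E)\simeq\KH(\E)$ for every exact category $\E$.
\end{theorem}

\begin{proof}
View $\C$ as an exact $\infty$--category in which every cofibre sequence is a conflation. Then $\St\C=\C$ and $\eff\C=\fp\T$. By Reminder~\ref{exact}, \ref{Fef} and \ref{Ftr}, the spectrum $\KH(\C)$ is the cofibre of the map induced by the exact functor
\[
q:\fp\T\subset\Ac\C\subset\Perf\C^\oplus\la\Perf\T^\oplus .
\]
Let $F$ come from the cofibre sequence $X\to Y\to Z$. Then $q(F)$ is the complex $X\to Y\to Z$, and so $H^0q(F)\cong F$ and $H^{-2}q(F)\cong\Sigma^{-1}F$. These isomorphisms are natural, since every map $F\to F'$ lifts to a map of cofibre sequences. By \ref{post} we obtain an exact functor $t:\fp\T\to\N(\fp\T)$, with $Ut=1$ and $\chi t=q$. By Theorem~\ref{key}, $t$ is an equivalence on $\KH$. Hence $q$ and $\chi$ have the same cofibre.
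\end{proof}

\section{Why One Cannot Keep Quillen's K--Groups}\label{Snogo}

Schlichting's theorem \cite{S1} leaves open the possibility of a functor which agrees with Quillen's theory on all exact categories, but lacks localisation. We first rule this out. The example rests on the fact that an action of a field in a homotopy category may lift to a model in more than one way; compare \cite{RV1}. Let
\[
L=\mathbb Q(x,y),\qquad\Lambda=L[a,b]/(a,b)^2 .
\]

\begin{theorem}\label{nogo1}
Let $\Phi$ be a functor from small triangulated categories to abelian groups, which takes isomorphic exact functors to equal maps. Let $\eta:K_2(\E)\to\Phi(D^b\E)$ be a homomorphism, natural in the exact category $\E$. Then $\eta$ is not injective when $\E$ is the category of finitely generated projective $\Lambda$--modules.
\end{theorem}

\begin{proof}
For $u$ and $v$ in the maximal ideal of $\Lambda$, let $g_{u,v}:L\to\Lambda$ be the ring homomorphism
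\[
g_{u,v}(f)=f+u\,\partial_xf+v\,\partial_yf .
\]
Let $\M$ be the exact category of complexes $P^{-1}\to P^0$ in $\E$, and let $\Tot:D^b\M\to D^b\E$ be the total complex. Let $f\in L$ act on the object $a:\Lambda\to\Lambda$ of $\M$ by the pair $(g_{u,0}(f),g_{u,b}(f))$. This is a map of complexes, because $ab=0$. We obtain exact functors $h_u$ from finite dimensional $L$--vector spaces to $\M$.

The actions for $u=a$ and for $u=0$ differ by $(a\,\partial_xf,\ a\,\partial_xf)$, which is null homotopic. An exact functor out of the triangulated category $D^b(L)$ is determined by the image of $L$, together with the action of the field on it. Hence $\Tot\circ D^b(h_a)$ and $\Tot\circ D^b(h_0)$ are isomorphic.

Put $\psi=\Phi(\Tot)\,\eta:K_2(\M)\to\Phi(D^b\E)$. By additivity, the two terms of a complex give an isomorphism $K_2(\M)\cong K_2(\Lambda)^2$; write an element as $(\xi^{-1},\xi^0)$. The functor $P\mapsto(0\to P)$, followed by $\Tot$, is the identity. The functor $P\mapsto(1:P\to P)$, followed by $\Tot$, is isomorphic to zero. By the naturality of $\eta$,
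\[
\psi(\xi^{-1},\xi^0)=\eta(\xi^0-\xi^{-1}).
\]
Naturality also shows that $\psi$ takes equal values on the images of the symbol $\{x,y\}\in K_2(L)$ under $h_a$ and under $h_0$. So $\eta$ kills
\[
\{x+a,y+b\}-\{x+a,y\}-\{x,y+b\}+\{x,y\}=\{1+a/x,\ 1+b/y\}.
\]
This element is not zero. Its image under $d\log$ in $\Omega^2_{\Lambda/L}\otimes_\Lambda L=L\,da\wedge db$ is $(xy)^{-1}da\wedge db$.
\end{proof}

The second restriction is a short deduction from results in the literature.

\begin{theorem}\label{nogo2}
Let $\Phi$ be a functor from small triangulated categories to spectra. Suppose it commutes with filtered colimits, inverts idempotent completion, and satisfies Theorem~\ref{loc}. Then $\pi_0\Phi(\T)\not\cong K_0(\T)$ for some idempotent complete $\T$.
\end{theorem}

\begin{proof}
In this proof stable $\infty$--categories need not be $\mathbb Z$--linear. Write $h\C$ for the homotopy category of $\C$. By \cite[\S3]{RSW}, which builds on \cite{KW}, there is an endofunctor $\Gamma$ of the idempotent complete stable $\infty$--categories such that $E(\Gamma\C)\simeq\Omega E(\C)$, for every localising invariant $E$ which commutes with filtered colimits. Both $K$ and $\Phi h$ are such invariants. If the theorem failed, we would have
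\[
\pi_n\Phi(h\C)\cong\pi_0\Phi(h\Gamma^n\C)\cong K_0(\Gamma^n\C)\cong K_n(\C)
\]
for all $n\ge0$. So $K_n(\C)$ would depend only on $h\C$. But for $p>3$ the stable module categories of $\mathbb Z/p^2$ and of $\mathbb F_p[\varepsilon]/(\varepsilon^2)$ are equivalent as triangulated categories, and have different groups $K_4$ \cite{S1,MR}.
\end{proof}

\end{document}
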